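\documentclass[11pt, leqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\def\qed{\hfill $\square$}
\newcommand{\RR}{\mathbb{R}}
\def\Ric{\operatorname{Ric}}
\def\supp{\operatorname{supp}}
\numberwithin{equation}{section}

\begin{document}

\title{\bf \Large Backward nonuniqueness for the porous medium equation\\
and backward uniqueness for fast diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that backward uniqueness fails for the porous medium equation, in every dimension and for every $m>1$: different nonnegative, continuous, compactly supported data can evolve into the same state in finite time. For fast diffusion in the Aronson-B\'enilan range we prove the opposite. A two-sided estimate of Aronson-B\'enilan and Li-Yau type gives backward uniqueness of positive solutions on complete manifolds with nonnegative Ricci curvature, with no condition at infinity.
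\end{abstract}

\section{Introduction}

The nonlinear diffusion equation
\begin{equation}\label{pme}
\partial_t u=\Delta u^m,\qquad u\ge 0,
\end{equation}
is called the porous medium equation (PME) when $m>1$ and the fast diffusion equation (FDE) when $0<m<1$. It describes gas filtration, groundwater flow and diffusion in plasmas, and it generates a contraction semigroup in $L^1(\RR^n)$. The monographs \cite{V1,V2} present the theory. We are concerned with {\sl backward uniqueness}: if two solutions agree at a time $T$, do they agree at earlier times? In other words, is the semigroup injective?

For the heat equation the answer is yes. The same holds for uniformly parabolic equations with sufficiently regular coefficients, by the work of Lions and Malgrange (\cite{LM}), Agmon and Nirenberg (\cite{AN}) and many others, cf. \cite{Gh,WZ}. Miller's example (\cite{Mi}) shows that H\"older continuity of the coefficients is not enough. These results cover solutions of \eqref{pme} which stay away from zero and infinity. Cannarsa and Yamamoto (\cite{CY}) treat linear and semilinear equations with a prescribed degeneracy. For $m<m_c:=1-2/n$ backward uniqueness fails for a simple reason, namely extinction in finite time (\cite{V2}). Solutions of the PME conserve mass and have no extinction. As far as we know, the question for the PME has remained open, even when $n=1$.

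Our starting point is the estimate of Aronson and B\'enilan (\cite{AB}) for the pressure $v:=\frac{m}{m-1}u^{m-1}$ of a solution on $\RR^n$,
\begin{equation}\label{AB}
\Delta v\ge-\frac{\kappa}{t},\qquad \kappa:=\frac{n}{n(m-1)+2},\qquad m>m_c .
\end{equation}
Lu, Ni, V\'azquez and Villani (\cite{LNVV}) localized it by applying the method of Li and Yau (\cite{LY}) to the quantities
$$
F_\alpha:=\alpha\frac{v_t}{v}-\frac{|\nabla v|^2}{v}.
$$
For nonnegative Ricci curvature their result reads as follows.

\begin{theorem}[\cite{LNVV}]\label{thm.LNVV}
Let $u$ be a positive smooth solution of \eqref{pme} on $B(\mathcal O,R)\times[0,T]$, where $B(\mathcal O,R)$ is a ball with $\Ric\ge0$ in a complete manifold. Then on $B(\mathcal O,R/2)\times(0,T]$
$$
\mp F_\alpha\le C(n,m,\alpha)\left(\frac1t+\frac{\sup|v|}{R^2}\right).
$$
The upper sign applies if $m>1$ and $\alpha>1$, the lower sign if $m_c<m<1$ and $0<\alpha<1$.
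\end{theorem}

For the FDE the identity behind this theorem can also be used with $\alpha<0$, and then it controls the solution from both sides. From this we deduce that for $m_c<m<1$ {\sl any two positive solutions on a complete manifold with $\Ric\geq 0$ which agree at time $T$ agree at all earlier times} (Theorem \ref{thm.fde}). No growth, decay or integrability is assumed.

For the PME the identity gives a bound on one side only. Our main result is that this reflects a real obstruction: {\sl for all $n\ge1$ and $m>1$ the PME semigroup is not injective} (Theorem \ref{thm.pme} and Corollary \ref{cor.pme}). In fact an infinite-dimensional family of continuous, compactly supported, radial data is mapped to a single state. The pressure of that state is analytic up to the free boundary and concave on its support. It follows that backward uniqueness also fails for the $p$-Laplacian heat equation on the line when $p>2$ (Corollary \ref{cor.plap}).

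Thus for nonnegative integrable solutions on $\RR^n$, backward uniqueness holds if $m_c<m\le1$ and fails if $m>1$ or $m<m_c$. We do not decide the remaining exponent $m=m_c$, $n\ge3$.

The counterexample uses ideas from control theory: the duality between observation and control (\cite{DR}), the iteration over shrinking time intervals of Lebeau and Robbiano (\cite{LR}), and the use of time analyticity to propagate smallness (cf. \cite{AEWZ}). The closest work in this direction is that of Geshkovski (\cite{Ge}), who proved local null controllability of a regularized perturbation equation around the Barenblatt solution. In our setting the equation is not modified and there is no external force. The control is part of the initial datum.

\medskip

\noindent{\sc Organization.} In \S\ref{sec.pre} we explain the difference between the two equations and collect the facts we need about the PME. In \S\ref{sec.lin} we study analytic solutions near the Barenblatt solution and their linearization. The counterexample is constructed in \S\ref{sec.pme}. The FDE is treated in \S\ref{sec.fde}, which is independent of \S\ref{sec.lin} and \S\ref{sec.pme}.

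\section{Backward uniqueness and the Aronson-B\'enilan estimate}\label{sec.pre}

The difference $w$ of two solutions satisfies $w_t=\Delta(aw)$, where $a$ is an average of the diffusivity $mu^{m-1}=(m-1)v$. The classical logarithmic convexity argument needs an upper bound for $a_t/a$, hence for $v_t/v$. Now the pressure solves
\begin{equation}\label{press}
v_t=(m-1)v\Delta v+|\nabla v|^2,
\end{equation}
and with $\mathcal L:=\partial_t-(m-1)v\Delta$ one has, for positive solutions and every real $\alpha$,
\begin{equation}\label{key}
\begin{split}
\mathcal LF_\alpha={}&2(m-1)\left(|\nabla^2v|^2+\Ric(\nabla v,\nabla v)\right)+2m\langle\nabla F_\alpha,\nabla v\rangle\\
&+(\alpha-1)\left(\frac{v_t}{v}\right)^2+F_1^2 .
\end{split}
\end{equation}
This is \cite[Proposition 3.1]{LNVV}. For $m_c<m<1$ the quadratic terms have a common sign for all $\alpha<1$, and both signs of $\alpha$ are available. For $m>1$ one needs $\alpha\ge1$, which bounds $v_t/v$ only from below.

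For the PME the upper bound is indeed false at an advancing front. A small amount of mass lying ahead of the front stays almost at rest until the front arrives, and then diffuses into the bulk. So mass placed in the vacuum at time zero acts as a boundary control at a later time of our choice. We shall use infinitely many shells of such mass, all of which are absorbed before a finite time $T$.

\medskip

From here to the end of \S\ref{sec.pme} we take $m>1$, work on $\RR^n$, and put
$$
\sigma:=\frac1{m-1},\qquad\gamma:=2n(m-1)+4 .
$$
The letters $C,c,\theta$ denote positive constants which depend only on $n$ and $m$ and may change from line to line. Balls are closed, and $B(r):=B(0,r)$. All data are nonnegative, bounded and compactly supported. We use the following standard facts (\cite{V1}, and \cite{BrC} for uniqueness).

\smallskip

(a) There is a unique bounded distributional solution in $C([0,T];L^1)$. It is continuous for $t>0$, has compact support, and is bounded by the supremum of the datum. The comparison principle holds, also in cylinders with ordered lateral data.

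(b) For two solutions, $\partial_t|u-\tilde u|\le\Delta|u^m-\tilde u^m|$ in distributions, and $\|u-\tilde u\|_{1}$ is nonincreasing in time.

(c) Estimate \eqref{AB} holds in distributions. Consequently $t^\kappa u$ and $\supp u(t)$ are nondecreasing in $t$.

\smallskip

By uniqueness, radial data give radial solutions, and the sum of two solutions is a solution as long as their supports are disjoint. The next consequence of \eqref{AB} will keep the shells apart from the bulk until they are needed.

\begin{lemma}\label{lem.supp}
Let $u\le1$ be a solution and let $0\le s<s'\le1$.

\noindent{\rm(1)} If $u(s)=0$ on $B(x_0,d)$ and $v\le d^2/(2\gamma)$ on $B(x_0,d)\times(s,s']$, then $u(x_0,t)=0$ for $s<t\le s'$.

\noindent{\rm(2)} Assume that $s>0$, that $\supp u(s)\subset B(r)$, and that $\int_{|x|>r}u(t)\le\mu\le1$ for $s\le t\le s'$. Then $\supp u(s')\subset B(r+C\mu^\theta s^{-1/2})$.
\end{lemma}

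\noindent{\sl Proof.} (1) Compare $v$ on the cylinder with the classical waiting-time solution $|x-x_0|^2/(\gamma(2-t))$ of \eqref{press}.

(2) Put $\ell=\mu^{1/(2n)}$, and let $|x_0|\ge r+\ell$ and $s\le t\le s'$. By \eqref{AB} the function $v(\cdot,t)+\kappa|x-x_0|^2/(2ns)$ is subharmonic. The mean value inequality on $B(x_0,\ell)$, the bound $u\le1$ and Jensen's inequality give
$$
v(x_0,t)\le C(\mu\ell^{-n})^{\min(1,m-1)}+C\ell^2/s\le C\mu^{2\theta}/s .
$$
Now apply (1). \qed

\section{Analytic solutions of the PME and their linearization}\label{sec.lin}

\noindent{\bf\ref{sec.lin}.1} We regard radial functions as functions of $y=|x|^2$, so that $\Delta f=4yf_{yy}+2nf_y$ and $\nabla f\cdot\nabla g=4yf_yg_y$. We allow $y$ and $t$ to be complex. Analyticity of moving fronts is known in much greater generality (\cite{An,Ko}), but the elementary setting below gives the bounds that we need.

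Let $\frac12\le\rho\le1$ and let $S\subset\mathbb C$ be compact and convex. For $f=\sum_{j\ge0}f_j(t)y^j$, with $f_j$ continuous on $S$ and holomorphic in its interior, put
$$
\|f\|_{\rho,S}:=\sum_{j\ge0}(1+j)^2\rho^j\sup_S|f_j| .
$$
We write $\|f\|_\rho$ if $f$ does not depend on $t$. We fix $b>0$ small, depending only on $n$ and $m$. The Barenblatt pressure is the positive part of the solution
$$
V=b(1+\gamma t)^{-2n(m-1)/\gamma}-\frac{y}{1+\gamma t}
$$
of \eqref{press}. Let
$$
S_s:=\{t:\ |\operatorname{Im}t|\le\operatorname{Re}t-s,\ \operatorname{Re}t\le T_0\},
$$
where $T_0\in(0,\frac12]$ is fixed so small that $\|V-(b-y)\|_{1,S_0}\le b/200$.

A {\sl reference pressure} with vertex $s\in[0,T_0)$ and radius $\rho$ is a solution $v$ of \eqref{press} for $|y|\le\rho$, $t\in S_s$, which is real for real $y,t$ and satisfies
\begin{equation}\label{ref}
\|v-(b-y)\|_{\rho,S_s}\le b/100 .
\end{equation}
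It remains one if we increase $s$ or decrease $\rho$. We have $|v_y+1|\le b/100$, and $\Delta v\le-n$ for real $y,t$. By Rouch\'e's theorem $v(\cdot,t)$ has exactly one zero $Y(t)$, and $|Y-b|\le b/100$. Hence
\begin{equation}\label{front}
v=(Y-y)k,\qquad|k-1|\le b/100,\qquad Y'=4k_1Y,\quad k_1(t):=k(Y(t),t),
\end{equation}
where the last equation comes from \eqref{press} at $y=Y$.

For real $t$ put $R(t):=\sqrt{Y(t)}$. Then $R\le\frac12$ and $c\le R'\le C$. On $\{|x|<R(t)\}$ define
$$
U:=\left(\frac{v}{m\sigma}\right)^\sigma,\qquad J:=\frac{dU}{dv}=\sigma(m\sigma)^{-\sigma}v^{\sigma-1},
$$
and extend both by zero. Since $U$ and $\nabla U^m=U\nabla v$ vanish at the front, $U$ is a solution of the PME. It satisfies $U\le1$.

The linearization of \eqref{press} at $v$, and the dual of the linearization of \eqref{pme} at $U$, are
\begin{align}
h_t&=(m-1)(v\Delta h+h\Delta v)+2\nabla v\cdot\nabla h,\label{lin}\\
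-\Psi_t&=(m-1)v\Delta\Psi.\label{dual}
\end{align}

\begin{lemma}\label{lem.exist}
Let $v$ be a reference pressure with vertex $s$ and radius $\rho$.

\noindent{\rm(1)} For every polynomial $h_0(y)$, equation \eqref{lin} has a solution with $h(s)=h_0$ and $\|h\|_{\rho,S_s}<\infty$.

\noindent{\rm(2)} Let $s<t_1\le T_0$ and let $S$ be the square with diagonal $[s,t_1]$. For every polynomial $\psi(y)$, equation \eqref{dual} has a solution with $\Psi(t_1)=\psi$ and $\|\Psi\|_{\rho,S}<\infty$.

\noindent{\rm(3)} If $\|h_0\|_\rho\le b$, then \eqref{press} has a solution $\tilde v$ with $\tilde v(s)=v(s)+h_0$ and $\|\tilde v-v\|_{\rho,S_s}\le2\|h_0\|_\rho$.

Real data give solutions which are real for real $y,t$.
\end{lemma}

\noindent{\sl Proof.} Write $v=-y+q$, so that $\|q\|_{\rho,S_s}\le2b$. Take as time variable $t-s$ in (1) and (3), and $t_1-t$ in (2). It ranges over a convex subset of $\{|\arg t|\le\pi/4,\ |t|\le1\}$ containing $0$. The unknown $f=h$, $\Psi$ or $\tilde v-v$ has to solve
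$$
f_t+\Lambda f=\mathcal B(q,f),
$$
with the additional term $(m-1)f\Delta f+|\nabla f|^2$ on the right in case (3). Here $\mathcal B$ is a linear combination of $q\Delta f$, $f\Delta q$ and $\nabla q\cdot\nabla f$. The operator $\Lambda$ is $(m-1)y\Delta$ in case (2), and $(m-1)(y\Delta+2n)+8y\partial_y$ otherwise. In all cases
$$
\Lambda y^j=\lambda_jy^j,\qquad\lambda_j\ge2(m-1)j^2 .
$$
Let $\|\cdot\|'$ be the norm without the factor $(1+j)^2$. It is submultiplicative, so $\|f\Delta g\|'+\|\nabla f\cdot\nabla g\|'\le C\|f\|\|g\|$. Integrating along the segment from $0$ to $t$ we get
$$
\Big|\int_0^te^{-\lambda_j(t-t')}g_j(t')\,dt'\Big|\le\min\Big(1,\frac{\sqrt2}{\lambda_j}\Big)\sup|g_j| .
$$
Thus the Duhamel operator is bounded from $\|\cdot\|'$ to $\|\cdot\|$, while $e^{-t\Lambda}$ does not increase the norm. None of these constants depends on $b$. For small $b$ the contraction principle gives the three statements. \qed

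\medskip

\noindent{\bf\ref{sec.lin}.2} Let $f$ be one of the solutions $h,\Psi$ of Lemma \ref{lem.exist}. We fix the front by setting $\phi(\zeta,t):=f(Y(t)\zeta,t)$, and denote $\partial_\zeta$ by a prime. Put $W:=\zeta^{n/2-1}(1-\zeta)^{\sigma-1}$ and
$$
\mathcal A\phi:=W^{-1}\big(\zeta(1-\zeta)W\phi'\big)'=\zeta(1-\zeta)\phi''+\Big(\frac n2(1-\zeta)-\sigma\zeta\Big)\phi' .
$$
By \eqref{front} we have $\phi_t=f_t+4k_1\zeta\phi'$ and $(m-1)v\Delta f=4(m-1)k\mathcal A\phi+4k\zeta\phi'$. Therefore
\begin{equation}\label{frame}
\pm\phi_t=c_0\big(\mathcal A\phi+\zeta(1-\zeta)c_1\phi'+c_2\phi\big),\qquad c_0=4(m-1)k .
\end{equation}
The sign is $+$ for \eqref{lin} and $-$ for \eqref{dual}, and respectively
$$
(c_1,c_2)=\Big(\frac{\sigma(k+k_1+2v_y)}{(1-\zeta)k},\frac{\Delta v}{4k}\Big),\qquad
(c_1,c_2)=\Big(\frac{\sigma(k-k_1)}{(1-\zeta)k},0\Big).
$$
Both numerators of $c_1$ vanish at $\zeta=1$. So $c_0,1/c_0,c_1,c_2$ are holomorphic and bounded by $C$ for $|Y(t)\zeta|<\rho$. We write $\|\cdot\|_W$ for the norm of $L^2((0,1),Wd\zeta)$. At real times $\|\phi\|_W^2$ is comparable to $\int|f|^2J\,dx$.

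\begin{lemma}\label{lem.energy}
Let $t_0$ be the time at which the datum of $f$ is prescribed. Then $\|\phi(t)\|_W\le C\|\phi(t_0)\|_W$ for all complex $t$ in the domain of $f$.
\end{lemma}

\noindent{\sl Proof.} Consider a ray $t=t_0\pm re^{i\vartheta}$ with $|\vartheta|\le\pi/4$. By \eqref{front}, $\operatorname{Re}(e^{i\vartheta}c_0)\ge c$. Since $\zeta(1-\zeta)W$ vanishes at $0$ and $1$, an integration by parts gives
$$
\frac d{dr}\|\phi\|_W^2\le\int_0^1\Big(\zeta(1-\zeta)\big(-c|\phi'|^2+C|\phi||\phi'|\big)+C|\phi|^2\Big)W\,d\zeta\le C\|\phi\|_W^2 .
$$
\qed

\medskip

Next we solve the equation sideways, in the manner of Ovsyannikov (\cite{Ov}). For a real time $t_*$ let $D_r:=\{t:|t-t_*|\le r\}$.

\begin{lemma}\label{lem.side}
Let $\tau>0$ be small and let $D_\tau$ lie in the domain of $f$. Assume that either
$$
{\rm(a)}\ \ \|\phi(t)\|_W\le K\ \text{ on }D_\tau,\qquad\text{or}\qquad{\rm(b)}\ \ |\phi(1,t)|\le K\ \text{ on }D_\tau .
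$$
Then $|f(y,t)|\le e^{C/\tau^2}K$ for $|y|\le\rho-C\tau$ and $t\in D_{\tau/2}$.
\end{lemma}

\noindent{\sl Proof.} (i) We begin with an iteration. Let $\tau/2\le r_1\le\tau$, and let $Z(\ell,r)\ge0$ be bounded and nondecreasing in $r\in[0,r_1]$. Suppose that
\begin{equation}\label{ovs}
Z(\cdot,r)\le K'+\frac Cd\,\mathcal KZ(\cdot,r+d),\qquad0<d\le r_1-r,
\end{equation}
where $\mathcal K$ is a positive linear operator with $\mathcal K^j1\le C^j/(j!)^2$. Iterate \eqref{ovs} with $d_i=\tau i^{-3/2}/24$, whose sum is less than $\tau/8$. The remainder tends to zero, and we obtain
\begin{equation}\label{ovs2}
Z(\cdot,r_1-\tau/8)\le K'\sum_{j\ge0}\frac{(C/\tau)^j}{(j!)^{1/2}}\le e^{C/\tau^2}K' .
\end{equation}

(ii) We claim that
\begin{equation}\label{half}
|\phi(\tfrac12,t)|+|\phi'(\tfrac12,t)|\le e^{C/\tau^2}K\qquad\text{on }D_{3\tau/4}.
\end{equation}
With $I:=\exp\int_1^\zeta c_1$, equation \eqref{frame} becomes
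\begin{equation}\label{ode}
\big(\zeta(1-\zeta)WI\phi'\big)'=WI\,(\pm\phi_t/c_0-c_2\phi).
\end{equation}
In case (a), Cauchy's estimate gives $\|\phi_t\|_W\le CK/\tau$ on $D_{3\tau/4}$. On $[\frac14,\frac34]$, \eqref{ode} is a regular ordinary differential equation whose solution and right-hand side are bounded in $L^2$ by $CK/\tau$. This gives \eqref{half}.

In case (b) we integrate \eqref{ode} from $\zeta=1$. For $0<\ell\le\frac12$,
\begin{equation}\label{flux}
|\phi'(1-\ell,t)|\le C\ell^{-\sigma}\int_0^\ell\lambda^{\sigma-1}(|\phi_t|+|\phi|)(1-\lambda,t)\,d\lambda .
\end{equation}
By Cauchy's estimate in $t$, the function $Z(\ell,r):=\sup_{D_r}|\phi(1-\ell,\cdot)|$ satisfies \eqref{ovs} with $r_1=\tau$, $K'=K$ and
$$
\mathcal KZ(\ell)=\int_0^\ell\xi^{-\sigma}\int_0^\xi\lambda^{\sigma-1}Z(\lambda)\,d\lambda\,d\xi,\qquad
\mathcal K^j1=\frac{\ell^j}{j!\,\sigma(\sigma+1)\cdots(\sigma+j-1)} .
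$$
So \eqref{ovs2} bounds $\phi$ on $[\frac12,1]\times D_{7\tau/8}$, and one more use of \eqref{flux} gives \eqref{half}.

(iii) Let $\varrho:=\rho/\max_{D_\tau}|Y|$. Then $2\le\varrho\le C$. Let $\zeta(\ell)$ be the path, parametrized by arclength, which goes vertically from $\frac12$ to the circle $|\zeta|=\varrho$ and then once around it. It stays at distance at least $\frac12$ from $0$ and $1$. Along the path \eqref{frame} is a first-order linear equation for $\phi'$, with bounded coefficient and with source bounded by $C(|\phi_t|+|\phi|)$. Two integrations show that $Z(\ell,r):=\sup_{D_r}|\phi(\zeta(\ell),\cdot)|$ satisfies \eqref{ovs} with $r_1=3\tau/4$, $K'=e^{C/\tau^2}K$ and
$$
\mathcal KZ(\ell)=\int_0^\ell(\ell-\lambda)Z(\lambda)\,d\lambda,\qquad\mathcal K^j1=\frac{\ell^{2j}}{(2j)!}.
$$
By \eqref{ovs2} and the maximum modulus principle, $|\phi|\le e^{C/\tau^2}K$ for $|\zeta|\le\varrho$, $t\in D_{\tau/2}$. Finally $\varrho|Y(t)|\ge\rho-C\tau$ by \eqref{front}. \qed

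\medskip

\noindent{\bf\ref{sec.lin}.3} We return to real variables. Let $\Omega$ be the open unit ball. Let $\mathcal T$ be the space of real polynomials in $|x|^2$ which vanish on $\partial\Omega$, with the norm $[\psi]:=\sup_\Omega|\Delta\psi|$. Note that $|\psi|\le[\psi]$ on $\Omega$. Given $\psi\in\mathcal T$ and $t_1\in(s,T_0]$, let $\Psi$ be the solution in Lemma \ref{lem.exist}(2). For $|x|\le R(t_1)$ let $t_x$ be the first time in $[s,t_1]$ at which $|x|\le R(t)$. For $s\le t\le t_1$ define
$$
P_{t,t_1}\psi(x):=\begin{cases}\Psi(x,\max(t,t_x)),&|x|\le R(t_1),\\ \psi(x),&|x|\ge R(t_1).\end{cases}
$$
This is the dual solution, kept constant in time in the vacuum.

\begin{lemma}\label{lem.dual}
\noindent{\rm(1)} The maxima of $|\Psi(t)|$ and of $|\Delta\Psi(t)|$ over $B(R(t))$ are nondecreasing in $t\in[s,t_1]$.

\noindent{\rm(2)} The function $\bar\psi(x,t):=P_{t,t_1}\psi(x)$ is $C^1$, and $\nabla\bar\psi$ is Lipschitz. Almost everywhere in $\Omega\times(s,t_1)$,
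$$
\bar\psi_t+mU^{m-1}\Delta\bar\psi=0,\qquad|\bar\psi|\le[\psi],\qquad|\Delta\bar\psi|\le m[\psi].
$$

\noindent{\rm(3)} If $h$ is a solution from Lemma \ref{lem.exist}(1), started at any time in $[s,t_1)$, then $\int h\Psi J\,dx$ is constant in time.
\end{lemma}

\noindent{\sl Proof.} (1) Each of $f=\pm\Psi,\pm\Delta\Psi$ solves an equation
$$
f_t+(m-1)v\Delta f+\beta\nabla v\cdot\nabla f+ef=0,\qquad\beta\ge0,\quad e\le0.
$$
Indeed $\beta=e=0$ for $\Psi$, while $\beta=2(m-1)$ and $e=(m-1)\Delta v$ for $\Delta\Psi$. Fix $t''\le t_1$ and $\epsilon>0$. Replacing $f$ by $f+\epsilon(t-t'')$ makes the left side positive for $t\le t''$. Suppose that the new function has a positive maximum over $\{t'\le t\le t'',\ |x|\le R(t)\}$ at a time $t<t''$. If $|x|<R(t)$ at this point, the left side is nonpositive, a contradiction. On the front we have $v=0$ and $(\partial_t+\beta\nabla v\cdot\nabla)v=(1+\beta)|\nabla v|^2>0$. So this vector field points into the region, and the left side is again nonpositive. Let $\epsilon\to0$.

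(2) On the front $\Psi_t=0$. Hence $\bar\psi$ is $C^1$, and $\nabla\bar\psi(x,t)=(\nabla\Psi)(x,\max(t,t_x))$ for $|x|\le R(t_1)$. On the front we also have $\nabla\Psi_t=-(m-1)\Delta\Psi\,\nabla v$ and $\nabla t_x=-\nabla v/|\nabla v|^2$. So for $R(t)<|x|<R(t_1)$,
$$
\Delta\bar\psi=(\Delta\Psi+\nabla\Psi_t\cdot\nabla t_x)(x,t_x)=m\,\Delta\Psi(x,t_x).
$$
The bounds follow from (1). The equation is \eqref{dual} where $U>0$, and it is trivial where $U=0$.

(3) Where $v>0$ we have $(Jh)_t=\Delta(Uh)$ and $(m-1)vJ=U$. Hence
$$
\frac d{dt}\int_{v>\epsilon}h\Psi J=\int_{v=\epsilon}\Big(\Psi\,\partial_\nu(Uh)-Uh\,\partial_\nu\Psi+h\Psi J\frac{v_t}{|\nabla v|}\Big).
$$
On $\{v=\epsilon\}$ we have $\partial_\nu U=-J|\nabla v|$ and $v_t=|\nabla v|^2+O(\epsilon)$. The terms of order $\epsilon^{\sigma-1}$ cancel, and the right side is $O(\epsilon^\sigma)$. \qed

\medskip

We can now prove the linear statement behind the construction. Part (1) says that a signed shell ahead of the front can almost cancel a given error. Part (2) says that a uniform positive shell acts almost like an analytic perturbation of the pressure.

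\begin{proposition}\label{prop.lin}
There is $N_0=N_0(n,m)$ with the following property. Let $v$ be a reference pressure with vertex $s\le T_0/2$ and radius $\rho\ge\frac34$. Let $\tau>0$ be small and $0<\eta<1$, and put
$$
s_i:=s+i\tau,\qquad A:=\{R(s_3)\le|x|\le R(s_4)\},\qquad P:=P_{s,s_8}.
$$

\noindent{\rm(1)} For every radial $w\in L^1$ supported in $B(R(s_1))$ there is a radial function $g_1$ supported in $A$ such that
$$
|g_1|\le e^{C/\tau^2}\eta^{-N_0}\|w\|_1,\qquad\Big|\int(w+g_1)P\psi\Big|\le\eta\|w\|_1[\psi]\quad\text{for all }\psi\in\mathcal T .
$$

\noindent{\rm(2)} There is a real power series $h_1(y)$ such that
$$
\|h_1\|_{\rho-C\tau}\le e^{C/\tau^2}\eta^{-N_0},\qquad\Big|\int_AP\psi-\int h_1\psi\,J(s_8)\Big|\le\eta[\psi]\quad\text{for all }\psi\in\mathcal T .
$$
\end{proposition}

\noindent{\sl Proof.} (1) Take $t_*=s+\frac72\tau$. The disc $D_{2\tau}$ lies in the square with diagonal $[s,s_8]$. By Lemmas \ref{lem.energy} and \ref{lem.side}(a), the holomorphic function $E(t):=\Psi(Y(t),t)$ is bounded by $e^{C/\tau^2}[\psi]$ on $D_\tau$. On $A$ we have $P\psi(x)=E(t_x)$. So the primitive $\int_{t_*}^tE$ is bounded by $C\|P\psi\|_{L^1(A)}$ on the segment $[s_3,s_4]$. We apply the two-constants theorem to this primitive in $D_\tau\setminus[s_3,s_4]$, and then Cauchy's estimate. The result is
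$$
\sup_{D_{\tau/4}}|E|\le e^{C/\tau^2}\|P\psi\|_{L^1(A)}^\theta[\psi]^{1-\theta}.
$$
By Lemma \ref{lem.side}(b), with $\tau/4$ in place of $\tau$, a bound of the same form holds for $|\Psi(t_*)|$ on $B(R(t_*))$. By Lemma \ref{lem.dual}(1) it holds for $|P\psi|$ on $B(R(s_1))$. Young's inequality now gives
$$
\Big|\int wP\psi\Big|\le\|w\|_1\Big(\eta[\psi]+e^{C/\tau^2}\eta^{-N_0}\|P\psi\|_{L^1(A)}\Big).
$$
By the Hahn-Banach theorem, the functional $(\psi,P\psi|_A)\mapsto-\int wP\psi$ extends with the same bound to $\mathcal T\times L^1_{\rm rad}(A)$. Its second component is the required $g_1\in L^\infty(A)$.

(2) Let $B:=B(R(s_4))$. By Lemma \ref{lem.dual}(1), $|\int_AP\psi|\le C\max_B|\Psi(s_4)|$. By the Hahn-Banach and Riesz theorems there is a radial signed measure $\nu$ on $B$, of total variation at most $C$, with
$$
\int_AP\psi=\int_B\Psi(s_4)\,d\nu\qquad\text{for all }\psi\in\mathcal T .
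$$
Since $\Psi(s_4)$ is radial and $|\Delta\Psi(s_4)|\le[\psi]$ on $B$, we have $|\nabla\Psi(s_4)|\le[\psi]$ there. Move and spread the mass of $\nu$ radially, over distances at most a small multiple of $\eta$. With an error at most $\eta[\psi]/2$, this replaces $\nu$ by a radial density $\bar\nu$ which is bounded by $C\eta^{-n}$ and supported at distance at least $c\eta$ from $\partial B$.

The norm of $\bar\nu/J(s_4)$ in $L^2(J(s_4)dx)$ is at most $C\eta^{-C}$. Polynomials in $y$ are dense among the radial functions of this space. So there is a real polynomial $h_0$, of norm at most $C\eta^{-C}$, with
$$
\Big|\int_AP\psi-\int h_0\Psi(s_4)J(s_4)\Big|\le\eta[\psi].
$$
Solve \eqref{lin} on $S_{s_4}$ with $h(s_4)=h_0$, and put $h_1:=h(s_8)$. The second assertion follows from Lemma \ref{lem.dual}(3). The disc of radius $2\tau$ about $s_8$ lies in $S_{s_4}$. So Lemmas \ref{lem.energy} and \ref{lem.side}(a) give $|h_1|\le e^{C/\tau^2}\eta^{-C}$ for $|y|\le\rho-C\tau$. After reducing the radius by another $\tau$, Cauchy's estimates give the first assertion. \qed

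\section{Backward nonuniqueness for the PME}\label{sec.pme}

\noindent{\bf\ref{sec.pme}.1} We first compare a reference solution with an arbitrary solution, for which no regularity of the free boundary is assumed. For a bounded radial function $w$ on $\Omega$ let $\Phi$ solve $-\Delta\Phi=w$ in $\Omega$, $\Phi=0$ on $\partial\Omega$. We use the norms
$$
\|w\|_{-1}:=\|\nabla\Phi\|_2,\qquad\|w\|_X:=\|w\|_1+\|w\|_{-1},\qquad
\|w\|_*:=\|\Phi\|_1=\sup_{\psi\in\mathcal T,\,[\psi]\le1}\int w\psi .
$$
The last equality holds because $\Delta\mathcal T$ consists of all polynomials in $|x|^2$. Put $r_0:=\sqrt b/2$. Radial functions in $H^1_0(\Omega)$ are bounded outside $B(r_0)$, and hence
\begin{equation}\label{Xnorm}
\|w\|_X\le C\big(\|w\|_1+\|w\|_{L^2(B(r_0))}\big).
\end{equation}

In this subsection $U$ comes from a reference pressure, and $u\le1$ is a radial solution supported in $B(\frac34)$ at the times considered. Put $w:=u-U$ and $q:=u^m-U^m$. Then $\Phi_t=-q$, so that
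\begin{equation}\label{energy}
\frac d{dt}\|w\|_{-1}^2=-2\int qw\le0 .
\end{equation}
In particular $\|w\|_X$ is nonincreasing. We also note that
\begin{equation}\label{qw}
U^{m-1}|w|\le|q|\le m|w|.
\end{equation}

\begin{lemma}\label{lem.cons}
For $t_0<t_1$ and $\psi\in\mathcal T$ with $[\psi]\le1$,
$$
\Big|\int w(t_1)\psi-\int w(t_0)P_{t_0,t_1}\psi\Big|\le C\|w(t_0)\|_X^{\frac{2m}{m+1}} .
$$
Consequently $\|w(t_1)\|_*\le m\|w(t_0)\|_*+C\|w(t_0)\|_X^{2m/(m+1)}$.
\end{lemma}

\noindent{\sl Proof.} Test $w_t=\Delta q$ with the function $\bar\psi$ of Lemma \ref{lem.dual}(2). The difference to be estimated equals $\iint(q-mU^{m-1}w)\Delta\bar\psi$. For all $u,U\ge0$,
$$
0\le q-mU^{m-1}w\le C(qw)^{\frac m{m+1}} .
$$
Indeed, both expressions are homogeneous of degree $m$, and on the segment $u+U=1$ we have $q-mU^{m-1}w\le Cw^2$ and $qw\ge cw^2$. H\"older's inequality and \eqref{energy} give the first claim. For the second, use $|\int w\bar\psi|=|\int\Phi\Delta\bar\psi|\le m\|w\|_*$ at time $t_0$. \qed

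\medskip

The next lemma recovers the strong norm from the weak one. It relies on the fact that the front advances.

\begin{lemma}\label{lem.up}
There is $\theta_1=\theta_1(n)\in(0,1)$ with the following property. Assume that $t_0+5\tau\le T_0$, and that $\supp u(t)\subset B(R(t+\tau))$ and $\|w(t)\|_*\le\omega$ for $t_0\le t\le t_0+\tau$. Then
$$
\|w(t_0+5\tau)\|_X\le C\tau^{-3}\omega^{\theta_1}\|w(t_0)\|_X^{1-\theta_1}.
$$
\end{lemma}

\noindent{\sl Proof.} Let $K:=\|w(t_0)\|_X$. We may assume $\omega\le CK$, since $\|w\|_*\le C\|w\|_{-1}$. By \eqref{energy} there is $t'\in[t_0,t_0+\tau]$ at which $\int qw\le K^2/\tau$. Since $U\ge c$ on $B(r_0)$, \eqref{qw} gives $\|w(t')\|_{L^2(B(r_0))}\le CK\tau^{-1/2}$. Nash's inequality, and an integration of $\partial_r|\Phi|^{3/2}$ from $r=1$, give
$$
\|\Phi\|_2\le C\|\Phi\|_1^{\frac2{n+2}}\|\nabla\Phi\|_2^{\frac n{n+2}},\qquad
\sup_{|x|\ge r_0}|\Phi|\le C\|\Phi\|_1^{\frac13}\|\nabla\Phi\|_2^{\frac23}.
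$$
Let $2\theta_1:=\min(\frac13,\frac2{n+2})$ and $H:=\|w(t')\|_{-1}$. Splitting the integral at $|x|=r_0$ we find
$$
H^2=\int\Phi(t')w(t')\le C\tau^{-1/2}K^2(\omega/K)^{2\theta_1}.
$$
It remains to show that $\|w(t_0+5\tau)\|_1\le C\tau^{-2}H$.

By \eqref{qw} we have $q^2\le mqw$, so \eqref{energy} gives $\int_{t'}^{t_0+5\tau}\!\int|q|\le CH$. Choose a smooth $\chi$ with $0\le\chi\le1$ and $|\Delta\chi|\le C\tau^{-2}$, which vanishes on $B(R(t_0+2\tau))$ and equals $1$ outside $B':=B(R(t_0+3\tau))$. Then $\chi w(t')=0$, and $\partial_t|w|\le\Delta|q|$ gives
$$
\int\chi|w(t)|\le C\tau^{-2}H,\qquad t'\le t\le t_0+5\tau .
$$
For $t\ge t_0+4\tau$ we have $U^{m-1}\ge c\tau$ on $B'$, so $|w|\le C|q|/\tau$ there. Hence $\int_{B'}|w(t)|\le C\tau^{-2}H$ for some $t\in[t_0+4\tau,t_0+5\tau]$. The $L^1$ contraction finishes the proof. \qed

\medskip

\noindent{\bf\ref{sec.pme}.2} Put $\delta(\tau):=\exp(-\tau^{-3})$. Given a reference pressure $v$ with vertex $s$, we say that a radial solution $u\le1$, defined for $t\ge0$, is {\sl $\tau$-close to $v$} if
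$$
\supp u(s)\subset B(R(s+\tau)),\qquad\|u(s)-U(s)\|_X\le\delta(\tau).
$$
In the following inductive step it is essential that the new reference pressure does not depend on $u$.

\begin{proposition}\label{prop.step}
There are $\lambda\in(\frac12,1)$, an integer $L>8$ and $\tau_0>0$, depending only on $n$ and $m$, with the following property. Let $0<\tau\le\tau_0$ and $\delta=\delta(\tau)$. Let $v$ be a reference pressure with vertex $s\in[\tau,T_0/2]$ and radius $\rho\ge\frac34$, which satisfies \eqref{ref} with $b/150$ in place of $b/100$. Then there is a reference pressure $\tilde v$, with vertex $s+L\tau$ and radius $\rho'=\rho-C\tau$, such that:

\noindent{\rm(1)} $\|\tilde v-v\|_{\rho',S_{s+L\tau}}\le\delta^{1/2}$.

\noindent{\rm(2)} For every solution $u$ which is $\tau$-close to $v$ there is a continuous radial function $g$, with $0\le g\le\delta^{1/2}$ and supported in $\{R(s+3\tau)\le|x|\le R(s+4\tau)\}$, such that the solution $\tilde u$ with datum $u(0)+g$ is $\lambda\tau$-close to $\tilde v$.
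\end{proposition}

\noindent{\sl Proof.} We keep the notation $s_i,A,P$ of Proposition \ref{prop.lin}. First we fix the constants. Put
$$
N:=(N_0+1)(N_0+2)+1,\qquad\theta_2:=\min\Big(\frac{m-1}{m+1},\frac\sigma2,\frac12\Big).
$$
Choose an integer $j_0$ with $(N+1)(1-\theta_1)^{j_0}\le\frac14$, and then $\epsilon>0$ with
\begin{equation}\label{eps}
N\epsilon\le\tfrac12,\qquad(1-N\epsilon)(1+\theta_2)\ge1+\epsilon .
\end{equation}
Set $L:=8+5j_0$ and $\lambda:=(1+\epsilon/2)^{-1/3}$, so that $\delta(\lambda\tau)=\delta^{1+\epsilon/2}$. Finally let
$$
\eta:=\delta^\epsilon,\qquad\mu_0:=\delta\eta^{-N_0-1},\qquad\mu:=\delta\eta^{-N}.
$$
By \eqref{eps}, $\mu\le\delta^{1/2}$ and $\mu^{1+\theta_2}\le\eta\delta$. As $\tau\to0$, every fixed positive power of $\delta$ is $o(e^{-C/\tau^2})$. We choose $\tau_0$ last, so that the finitely many comparisons of this kind made below are valid. Throughout, $\psi\in\mathcal T$ and $[\psi]\le1$.

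\medskip

(i) We construct $\tilde v$. Apply Proposition \ref{prop.lin}(2) with $\eta^{N_0+2}$ in place of $\eta$, and put $h:=\mu_0h_1$. Then
\begin{equation}\label{h}
\|h\|_{\rho'}\le\eta\mu,\qquad\Big|\mu_0\int_AP\psi-\int h\psi J(s_8)\Big|\le\eta\delta .
\end{equation}
Lemma \ref{lem.exist}(3) gives a reference pressure $\tilde v$ with vertex $s_8$, with $\tilde v(s_8)=v(s_8)+h$ and $\|\tilde v-v\|_{\rho',S_{s_8}}\le2\eta\mu$. Its restriction to $S_{s_L}$ satisfies (1). Let $\tilde U$ and $\tilde R$ be its density and front. Then $|\tilde R-R|\le\mu$, and at time $s_8$
\begin{equation}\label{taylor}
\|\tilde U-U-Jh\|_1\le C(\eta\mu)^{1+\theta_2},\qquad\|\tilde U-U\|_X\le C\eta\mu .
\end{equation}
To see the first bound, put $d=\eta\mu$ and recall that $|\nabla v|\ge c$ near the front. The integrand vanishes where $v<-2d$. The layer $|v|\le2d$ contributes at most $Cd^{1+\sigma}$. By Taylor's formula the rest contributes at most $Cd^2\int_{v>2d}v^{\sigma-2}\le Cd^{1+\theta_2}$. The second bound follows from the first and \eqref{Xnorm}.

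\medskip

(ii) We construct $g$. Let $u$ be $\tau$-close to $v$, and put $w_0:=u(s)-U(s)$. Proposition \ref{prop.lin}(1) gives $g_1$ with $|g_1|\le\mu_0$ and $|\int(w_0+g_1)P\psi|\le\eta\delta$. The function $\mu_0{\bf 1}_A+g_1$ takes values in $[0,2\mu_0]$. Approximate it in $L^1$, within $\eta\delta$, by a continuous radial function $g$ supported in $A$ with $0\le g\le2\mu_0$. Then
\begin{equation}\label{g}
\Big|\int(w_0+g)P\psi-\mu_0\int_AP\psi\Big|\le2\eta\delta .
\end{equation}

Let $G$ be the solution with $G(0)=g$. Since $G\le2\mu_0$, Lemma \ref{lem.supp}(1) shows that for $t\le1$ its support stays within distance $C\mu_0^{(m-1)/2}=o(\tau)$ of $A$. So it lies in $\{R(s_2)\le|x|\le R(s_5)\}$. On the other hand, supports are nondecreasing, so $\supp u(t)\subset B(R(s_1))$ for $t\le s$. Therefore $\tilde u=u+G$ on $[0,s]$, and $\tilde u\le1$. Moreover,
\begin{equation}\label{G}
\|\tilde u(s)-U(s)\|_X\le C\mu_0\le\frac\mu2,\qquad\|G(s)-g\|_*\le\int_0^s\!\!\int G^m\le C\mu^m\le C\eta\delta .
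\end{equation}

\medskip

(iii) We locate the support of $\tilde u$. Let $s_5\le t\le s_L$. Then $\tilde u(s)$ vanishes outside $B(R(t))$, and so does $U$ during $[s,t]$. By the $L^1$ contraction, the mass of $\tilde u$ outside this ball is at most $\mu$ during $[s,t]$. Since $s\ge\tau$, Lemma \ref{lem.supp}(2) gives $\supp\tilde u(t)\subset B(R(t)+o(\tau))$. In particular $\tilde u$ is supported in $B(\frac34)$ up to time $s_L$, and
\begin{equation}\label{supp}
\supp\tilde u(t)\subset B(\tilde R(t+\tau/2)),\qquad s_8\le t\le s_L .
\end{equation}

\medskip

(iv) We estimate the weak norm. Use, in this order, Lemma \ref{lem.cons}, \eqref{G} with $|\Delta P\psi|\le m$, \eqref{g}, \eqref{h} and \eqref{taylor}. Writing $\simeq$ for equality up to an error at most $C\eta\delta$, we get
\begin{align*}
\int(\tilde u-U)(s_8)\psi&\simeq\int(w_0+G(s))P\psi\simeq\int(w_0+g)P\psi\\
&\simeq\mu_0\int_AP\psi\simeq\int h\psi J(s_8)\simeq\int(\tilde U-U)(s_8)\psi .
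\end{align*}
Thus $\tilde w:=\tilde u-\tilde U$ satisfies $\|\tilde w(s_8)\|_*\le C\eta\delta$. By \eqref{G} and \eqref{taylor}, also $\|\tilde w(s_8)\|_X\le\mu$. Lemma \ref{lem.cons}, now applied to $\tilde v$, gives
\begin{equation}\label{weak}
\|\tilde w(t)\|_*\le C\eta\delta,\qquad s_8\le t\le s_L .
\end{equation}

\medskip

(v) We estimate the strong norm. Let $K_j:=\|\tilde w(s_{8+5j})\|_X/(\eta\delta)$, so that $K_0\le\eta^{-N-1}$. By \eqref{supp}, \eqref{weak} and Lemma \ref{lem.up}, $K_{j+1}\le C\tau^{-3}K_j^{1-\theta_1}$ for $j<j_0$. Hence
$$
K_{j_0}\le(C\tau^{-3})^{j_0}\eta^{-1/4}\le\eta^{-1/2}.
$$
This means that $\|\tilde w(s_L)\|_X\le\eta^{1/2}\delta=\delta(\lambda\tau)$. Together with \eqref{supp} it proves (2). \qed

\medskip

\noindent{\bf\ref{sec.pme}.3} We now iterate. Let $U_0(x):=\big((b-|x|^2)_+/(m\sigma)\big)^\sigma$ be the initial Barenblatt profile.

\begin{theorem}\label{thm.pme}
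Let $n\ge1$ and $m>1$. There are $T,\delta_0>0$ and a nonzero, continuous, compactly supported function $f\ge0$ on $\RR^n$ with the following property. For every continuous radial function $u_0$ with
$$
0\le u_0\le U_0,\qquad\int(U_0-u_0)\le\delta_0,
$$
there is a continuous radial function $g\ge0$, supported in $\{\sqrt b<|x|<1\}$, such that the solution of the PME \eqref{pme} with datum $u_0+g$ satisfies
$$
u(\cdot,T)=f .
$$
The support of $f$ is a ball, on which the pressure of $f$ is strictly concave and real analytic up to the boundary.
\end{theorem}

Since $g$ vanishes on the support of $U_0$, different functions $u_0$ give different data.

\medskip

\noindent{\sl Proof.} Let $\tau_1\le\tau_0$ be small, and define
$$
\tau_j:=\lambda^{j-1}\tau_1,\qquad\delta_j:=\delta(\tau_j),\qquad t_1:=\tau_1,\qquad t_{j+1}:=t_j+L\tau_j,\qquad T:=\lim t_j .
$$
Let $v_1:=V$, with vertex $t_1$ and radius $1$. Let $v_{j+1}$ be obtained from $v_j$ by Proposition \ref{prop.step} with $\tau=\tau_j$. Its hypotheses hold at every step provided that
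$$
T\le T_0/2,\qquad C\sum\tau_j\le\tfrac14,\qquad\sum\delta_j^{1/2}\le b/600,
$$
and this is the case for small $\tau_1$. The series $v_j(T)$ converge in $\|\cdot\|_{3/4}$ to a limit $v_\infty$ with $\|v_\infty-(b-y)\|_{3/4}\le b/100$. Hence the densities $U_j(T)$ converge uniformly to a function $f$ whose pressure on its support is $v_\infty(|x|^2)$. The Hessian of this pressure is $-2\,{\rm Id}+O(b)$, so $f$ has the stated properties. Note that $u_0$ has not been used so far.

By \eqref{Xnorm} we can choose $\delta_0$ so small that $\|u_0-U_0\|_X\le\delta_1$ for all admissible $u_0$. Let $u_1$ be the solution with datum $u_0$. By comparison it lies below the Barenblatt solution $U_1$. By the monotonicity of $\|\cdot\|_X$ it is therefore $\tau_1$-close to $v_1$.

Proposition \ref{prop.step} now gives continuous functions $0\le g_j\le\delta_j^{1/2}$ such that the solution $u_j$ with datum $u_0+g_1+\dots+g_{j-1}$ is $\tau_j$-close to $v_j$. The fronts satisfy
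$$
R_{j+1}(t_{j+1})\ge R_j(t_{j+1})-C\delta_j^{1/2}>R_j(t_j+4\tau_j).
$$
So the $g_j$ are supported in disjoint annuli, contained in $\{R_1(t_1)\le|x|\le\frac12\}$, and $R_1(t_1)>\sqrt b$. The sum $g:=\sum g_j$ is continuous. If $u$ is the solution with datum $u_0+g$, the $L^1$ contraction gives
$$
\|u(T)-U_j(T)\|_1\le\|u(0)-u_j(0)\|_1+\|u_j(t_j)-U_j(t_j)\|_1\le C\sum_{i\ge j}\delta_i^{1/2}+\delta_j .
$$
Letting $j\to\infty$ we obtain $u(T)=f$. \qed

\begin{corollary}\label{cor.pme}
Let $n\ge1$, $m>1$ and $T>0$. There are two solutions $u,\tilde u$ of the PME on $\RR^n$, with nonnegative, continuous, compactly supported data, such that
$$
u(t)\ne\tilde u(t)\quad\text{for }0\le t<T,\qquad u(t)=\tilde u(t)\quad\text{for }t\ge T .
$$
The same holds for the homogeneous Dirichlet and Neumann problems in any bounded smooth domain.
\end{corollary}

\noindent{\sl Proof.} Take two different functions $u_0$ in Theorem \ref{thm.pme}. The $L^1$ distance between the two solutions is continuous and nonincreasing. It is positive at $t=0$ and zero at some later time, so it has a first zero. Using the scaling $u\mapsto\alpha u(\beta x,\alpha^{m-1}\beta^2t)$ and a translation, we can move this zero to $T$ and keep both supports in a prescribed small ball up to that time. \qed

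\begin{corollary}\label{cor.plap}
For every $p>2$ backward uniqueness fails for the equation $z_t=(|z_x|^{p-2}z_x)_x$ on $\RR$, in the class of nonnegative, compactly supported solutions with $C^1$ data.
\end{corollary}

\noindent{\sl Proof.} Take $n=1$ and $m=p-1$ in Corollary \ref{cor.pme}, and let $\ell$ exceed the diameter of $\supp u(T)$. Then $z(x,t):=\int_{x-\ell}^xu(\xi,t)\,d\xi$ is a weak solution for $t\le T$, because the two terms of $z_x$ have disjoint supports. The same construction with $\tilde u$ gives a solution with a different datum and the same value at time $T$. \qed

\section{Backward uniqueness for the FDE}\label{sec.fde}

Let $(M^n,g)$ be complete and connected with $\Ric\ge0$, and let $r$ be the distance from a fixed point. Let $\max(0,m_c)<m<1$, so that $\gamma=4-2n(1-m)$ is positive. We consider positive smooth solutions of \eqref{pme} on $M\times(0,T]$, and work with $p:=-v>0$, which satisfies
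\begin{equation}\label{p}
p_t=(1-m)p\Delta p-|\nabla p|^2 .
\end{equation}
In this section constants may depend on the solutions and on the time interval. At points of the cut locus the Laplacian comparison $\Delta r\le(n-1)/r$ is used by means of Calabi's support functions, as in \cite{LY}.

\medskip

\noindent{\bf\ref{sec.fde}.1} The term $\sup|v|/R^2$ in Theorem \ref{thm.LNVV} is automatically bounded as $R\to\infty$. On $\RR^n$ this lower bound for $u$ goes back to Herrero and Pierre (\cite{HP}).

\begin{lemma}\label{lem.growth}
For every $t_1\in(0,T)$ we have $p\le C(1+r^2)$ on $M\times[t_1,T]$.
\end{lemma}

\noindent{\sl Proof.} Fix $0<t_0<t_1$. Choose $K>1/\gamma$ so large that $p\le K/T$ on $\{r\le1\}\times[t_0,T]$. On $\{r\ge1\}$ the function $\bar p:=Kr^2/(t-t_0)$ satisfies
$$
\bar p_t-(1-m)\bar p\Delta\bar p+|\nabla\bar p|^2\ge\frac{Kr^2(\gamma K-1)}{(t-t_0)^2}>0 .
$$
So the corresponding density $\underline u$ satisfies $0<\underline u_t<\Delta\underline u^m$. It tends to zero as $t\to t_0$ and as $r\to\infty$, and $\underline u\le u$ on $\{r=1\}$.

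If $\underline u^m-u^m$ were positive somewhere in $\{r\ge1\}\times(t_0,T]$, it would attain a positive maximum at a point with $r>1$ and $t>t_0$. At that point $\Delta\underline u^m\le\Delta u^m$, so $0<\underline u_t<u_t$. Since $u<\underline u$ and $m<1$, this gives $\partial_t\underline u^m<\partial_tu^m$, which is impossible at the maximum. Hence $p\le\bar p$ on $\{r\ge1\}$. \qed

\medskip

We now localize \eqref{key} as in \cite[\S4]{LNVV}, but with both signs of $\alpha$. On $\RR^n$ the resulting bounds also follow from \eqref{AB} and the B\'enilan-Crandall inequality (\cite{BeC,HP}).

\begin{proposition}\label{prop.two}
For every $t_1\in(0,T)$,
$$
\Theta:=\frac{|\nabla p|^2}p+\frac{|p_t|}p\le C\qquad\text{on }M\times[t_1,T].
$$
\end{proposition}

\noindent{\sl Proof.} Let $F:=F_\alpha=\alpha p_t/p+|\nabla p|^2/p$ with $\alpha=\pm\frac12$. We have $F_1=(1-m)\Delta p$ and $|\nabla^2p|^2\ge(\Delta p)^2/n$. So \eqref{key} gives
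\begin{equation}\label{coerc}
\mathcal LF+2m\langle\nabla F,\nabla p\rangle\le-\Big(\frac2{n(1-m)}-1\Big)F_1^2-(1-\alpha)\Big(\frac{p_t}p\Big)^2\le-c\,\Theta^2 .
\end{equation}
The last step uses $m>m_c$ and $|\nabla p|^2/p=F_1-p_t/p$.

Fix $0<t_0<t_1$. For $R\ge1$ let $\chi$ be a nonincreasing function of $r$ which equals $1$ for $r\le R/2$ and $0$ for $r\ge R$, with $|\nabla\chi|^2\le C\chi/R^2$ and $\Delta\chi\ge-C/R^2$. By Lemma \ref{lem.growth}, $p\le CR^2$ on $\{r\le R\}\times[t_0,T]$, with $C$ independent of $R$.

Suppose that $(t-t_0)\chi F$ has a positive maximum on $M\times[t_0,T]$. At the maximum point we have $\chi\nabla F=-F\nabla\chi$, $0<F\le\Theta$ and $|\nabla p||\nabla\chi|\le C(\chi\Theta)^{1/2}$. By \eqref{coerc},
$$
0\le\mathcal L\big((t-t_0)\chi F\big)\le\chi\Theta+(t-t_0)\big(-c\chi\Theta^2+C\chi^{1/2}\Theta^{3/2}+C\Theta\big).
$$
Multiplying by $(t-t_0)\chi$, we see that $Z:=(t-t_0)\chi\Theta$ satisfies $cZ^2\le C(Z+Z^{3/2})$ at this point. So the maximum is bounded independently of $R$. Letting $R\to\infty$ we get $F_{\pm1/2}\le C/(t-t_0)$. It remains to note that $\Theta\le2\max(F_{1/2},F_{-1/2})$. \qed

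\medskip

\noindent{\bf\ref{sec.fde}.2} Proposition \ref{prop.two} allows us to run the classical frequency argument (\cite{AN,Gh}) with a weight built from the solution itself.

\begin{theorem}\label{thm.fde}
Let $(M^n,g)$ be complete and connected with $\Ric\ge0$, and let $\max(0,m_c)<m<1$. Let $u_1,u_2$ be positive smooth solutions of the FDE \eqref{pme} on $M\times(0,T]$. If $u_1(T)=u_2(T)$, then $u_1=u_2$ on $M\times(0,T]$.
\end{theorem}

\noindent{\sl Proof.} (i) We work on $[t_1,T]$, with $t_1>0$ arbitrary. Let $p_T$ be the common value of $p_1$ and $p_2$ at time $T$. By Proposition \ref{prop.two}, $|\partial_tu_i|\le Cu_i$, and both $p_i(\cdot,t)$ are comparable to $p_T$. Define
$$
a:=m\int_0^1\big(\xi u_1+(1-\xi)u_2\big)^{m-1}d\xi,\qquad\psi(t):=\int_t^T(u_1^m-u_2^m)\,dt' .
$$
Then $a$ is comparable to $p_T$, and $|a_t|\le Ca$. Since $u_1(T)=u_2(T)$, we have $\Delta\psi=u_2-u_1$. Therefore
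$$
\psi_t=a\Delta\psi,\qquad\psi(T)=0 .
$$
With $\beta:=m/(1-m)$, Proposition \ref{prop.two} also gives
\begin{equation}\label{size}
|\psi|+|\psi_t|\le Cp_T^{-\beta},\qquad|\nabla\psi|+|\nabla\psi_t|\le Cp_T^{-\beta-1/2}.
\end{equation}

(ii) Take the locally Lipschitz weight $\omega:=p_T^{2\beta+1}(1+r^2)^{-n-1}$. By Proposition \ref{prop.two} and Lemma \ref{lem.growth},
\begin{equation}\label{weight}
a|\nabla\log\omega|^2\le C\Big(\frac{|\nabla p_T|^2}{p_T}+\frac{p_T}{1+r^2}\Big)\le C .
\end{equation}
Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the scalar product and norm of $L^2(M,a^{-1}\omega\,d{\rm vol})$ at time $t$. Put
$$
H:=\|\psi\|^2,\qquad E:=\int_M|\nabla\psi|^2\omega,\qquad f:=a\langle\nabla\log\omega,\nabla\psi\rangle .
$$
By \eqref{weight}, $\|f\|^2\le CE$. By \eqref{size}, \eqref{weight} and Lemma \ref{lem.growth}, all integrands below, as well as the vector fields $\omega\psi\nabla\psi$ and $\omega\psi_t\nabla\psi$, are bounded by $C(1+r^2)^{-n-1/2}$. This is integrable by Bishop's volume comparison. So we may differentiate under the integral and integrate by parts, and we find
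$$
E=-(\psi,\psi_t+f),\qquad E'=-2(\psi_t,\psi_t+f),\qquad|H'-2(\psi,\psi_t)|\le CH .
$$

(iii) Suppose that $H(t_1)>0$. On the maximal interval starting at $t_1$ on which $H>0$, let $\mathcal N:=E/H$ and $e:=\psi_t+f/2$. Then
$$
E'H-2E(\psi,\psi_t)=-2\big(\|e\|^2H-(\psi,e)^2\big)+\tfrac12\big(\|f\|^2H-(\psi,f)^2\big)\le CEH .
$$
Hence $\mathcal N'\le C\mathcal N$, and $\mathcal N$ is bounded. Consequently
$$
(\log H)'\ge-2\mathcal N-C\mathcal N^{1/2}-C\ge-C .
$$
So $H$ stays bounded away from zero up to time $T$, which contradicts $\psi(T)=0$. Therefore $\psi(t_1)=0$, and $u_2(t_1)-u_1(t_1)=\Delta\psi(t_1)=0$. \qed

\begin{corollary}
For $\max(0,m_c)<m<1$ the FDE semigroup is injective on the nonnegative functions in $L^1_{\rm loc}(\RR^n)$.
\end{corollary}

\noindent{\sl Proof.} In this range every nonzero datum gives a global solution which is continuous in $L^1_{\rm loc}$ for $t\ge0$, and positive and smooth for $t>0$ (\cite{HP}). Apply Theorem \ref{thm.fde} and let $t\to0$. \qed

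\begin{center}
{\bf Keywords:} Porous medium equation, fast diffusion equation, backward uniqueness, Aronson-B\'enilan estimate, free boundary, controllability.
\end{center}

\end{document}
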